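\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\F}{\mathbb F_2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}

\begin{document}

\title[Hilbert--Hadamard actions without coarse embeddings]{Proper actions on Hilbert--Hadamard spaces without coarse embeddings into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Novikov conjecture holds for groups which coarsely embed into Hilbert space, and for groups which act properly on an admissible Hilbert--Hadamard space. We show that the second class is not contained in the first. We construct a finitely generated group which has such an action but does not coarsely embed into any $L^p$-space, $1\le p<\infty$. As a consequence, there are finite graphs of bounded degree which coarsely embed, uniformly, into Hadamard manifolds but not into Hilbert space.
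\end{abstract}

\maketitle

Gong, Wu and Yu \cite{GWY} proved the Novikov conjecture for groups acting properly on a class of infinite-dimensional spaces of non-positive curvature, extending Kasparov's theorem for Hadamard manifolds \cite{Kas}. As they observe, most of the earlier cases of the conjecture can be proved by coarsely embedding the group into Hilbert space \cite{Yu,STY}. This leaves open whether their hypothesis is itself a special case of coarse embeddability.

\begin{question*}
Does every finitely generated group which acts properly on an admissible Hilbert--Hadamard space coarsely embed into Hilbert space?
\end{question*}

Throughout, actions are isometric, and an action is proper if $d(o,\gamma o)\to\infty$ as $\gamma$ leaves finite sets. The spaces in question are the following.

\begin{defin}[\cite{GWY}]
A \emph{Hilbert--Hadamard space} is a complete CAT(0) space all of whose tangent cones embed isometrically into Hilbert spaces. It is \emph{admissible} if it contains an increasing sequence of closed convex subsets, with dense union, each isometric to a finite-dimensional Riemannian manifold.
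\end{defin}

We answer the question in the negative.

\begin{thm}\label{thm: main}
There is a finitely generated group $\Gamma$ which acts properly on an admissible Hilbert--Hadamard space and does not coarsely embed into Hilbert space. Moreover, $\Gamma$ does not coarsely embed into any Banach space whose unit sphere uniformly embeds into Hilbert space.
\end{thm}

The last assertion covers all commutative and non-commutative $L^p$-spaces with $1\le p<\infty$, by way of the Mazur map \cite{Ray}. In contrast, Tian and Yu \cite{TY} have recently shown that the principal examples of Hilbert--Hadamard spaces studied in \cite{GWY} do coarsely embed into $L^p$-spaces.

The phenomenon can already be seen with finite graphs and finite-dimensional manifolds, of growing dimension.

\begin{cor}\label{cor: graphs}
There is a sequence of finite, connected, $6$-regular graphs which coarsely embed into Hadamard manifolds, with control functions independent of the graph, and which have no such embeddings into Hilbert space.
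\end{cor}

The usual obstruction to coarse embeddability is of no help here. Although expanders can embed into singular CAT(0) spaces \cite{Kon}, the Poincar\'e inequality of an expander persists, up to an absolute constant, for maps into Hadamard manifolds of any dimension \cite{Gro,IN}. Arzhantseva and Tessera \cite{AT1,AT2} found graphs and groups which fail to embed into Hilbert space although they contain no expander, and our graphs are relative expanders in the spirit of their work. Ours are double covers whose odd functions have a spectral gap. The main point is that the twist of such a cover can be realized as the holonomy of a connection over a Euclidean space with arbitrarily small curvature.

The group $\Gamma$ is a central extension of a graphical small cancellation group with the Haagerup property, of the kind built by Arzhantseva--Osajda and Osajda \cite{AO,Osa}. We note that the Novikov conjecture for $\Gamma$ therefore also follows from Deng's theorem on extensions \cite{Deng}. Our result concerns the geometric hypotheses, and is not a new case of the conjecture.

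\section{Preliminaries}\label{sec: prelim}

A map $f$ between metric spaces is a coarse embedding if
\[\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))\]
for some non-decreasing control functions $\rho_\pm$ tending to infinity. The orbit map of a proper action of a finitely generated group is a coarse embedding. We write $a\lesssim b$ when $a$ is at most an absolute constant times $b$. A path in a graph is reduced if it does not backtrack.

\subsection*{Tangent cones and products}
Let $c,c'$ be constant speed geodesics issuing from a point of a CAT(0) space. The ratio $d(c(t),c'(t))/t$ is non-decreasing in $t$, and its limit at $0$ is the distance between the corresponding points of the tangent cone. Such points are dense in the cone. By Schoenberg's theorem, a metric embeds isometrically into Hilbert space if and only if its square is conditionally negative definite. This condition passes to sums and to pointwise limits.

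\begin{lemma}\label{lemma: product}
Let $M_k$ be a sequence of admissible Hilbert--Hadamard spaces, each with a base point $o_k$ lying in one of its finite-dimensional convex pieces. Then the $\ell^2$-product $\{(y_k):\sum d(y_k,o_k)^2<\infty\}$ is an admissible Hilbert--Hadamard space.
\end{lemma}

\begin{proof}
The product is complete and CAT(0), and its geodesics project to constant speed geodesics. By monotonicity of the ratio above and dominated convergence, the squared distance in a tangent cone is the sum of the squared distances in the tangent cones of the factors. Finite products of finite-dimensional pieces, with the remaining coordinates at the base points, give admissibility.
\end{proof}

\subsection*{The graphs}
Fix a sequence $\Theta_n$ of finite, connected, $6$-regular graphs whose girths $g_n$ tend to infinity and whose diameters are $O(g_n)$ \cite{LPS}. Put $p_n=g_n/100$. We use two results about these graphs.

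The first is Osajda's labelling theorem \cite[Theorem 1]{Osa}. After passing to a subsequence, with $g_n\ge200$, the edges of $\bigsqcup\Theta_n$ can be oriented and labelled by a finite set $S$ so that reduced paths read reduced words, and so that the label of a reduced path of length at least $p_n$ in $\Theta_n$ appears on no other path of $\bigsqcup\Theta_m$. We write $e^-$ and $e^+$ for the initial and terminal vertices of an edge $e$.

The second is the theorem of Marcus, Spielman and Srivastava \cite{MSS} that every $d$-regular graph has a signed adjacency matrix whose largest eigenvalue is at most $2\sqrt{d-1}$. As $6-2\sqrt5>1$, we may fix a function $a$ from the edges of $\Theta_n$ to $\{0,1\}$ such that
\begin{equation}\label{eqn: MSS}
\sum_x|h(x)|^2\le\sum_e\big|(-1)^{a(e)}h(e^+)-h(e^-)\big|^2
\end{equation}
for every complex function $h$ on the vertices.

Let $B_n\to\Theta_n$ be the $\Z/2$-homology cover, as in \cite{AGS}, with the lifted labelling. It is a finite, connected, normal cover. A path in $B_n$ is closed exactly when its projection traverses every edge of $\Theta_n$ an even number of times. Given a closed path $c$ in $B_n$, add up the numbers $\pm a(e)$ along its projection, with the sign given by the direction of travel. The result is even, and we let $\sigma_n(c)\in\F$ be half of it, reduced modulo $2$. This defines a class $\sigma_n\in H^1(B_n;\F)$ which is invariant under the deck group.

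Let $E_n\to B_n$ be the double cover with monodromy $\sigma_n$, and let $\tau$ be its deck involution.

\begin{lemma}\label{lemma: gap}
If $\xi$ is a map from the vertices of $E_n$ to a Hilbert space and $\xi\circ\tau=-\xi$, then
\[\sum_x\|\xi(x)\|^2\le4\sum_e\|\xi(e^+)-\xi(e^-)\|^2.\]
In particular, $E_n$ is connected and $\sigma_n\ne0$.
\end{lemma}

\begin{proof}
We may assume $\xi$ is scalar valued. Let $D=\F^{E(\Theta_n)}\times\Z/4$ and put $d_e=(1_e,a(e))\in D$. Consider the cover of $\Theta_n$ with vertex set $V(\Theta_n)\times D$ in which the lifts of $e$ join $(e^-,d)$ to $(e^+,d+d_e)$. The union of a component and its translate by $(0,2)$ is a copy of $E_n$, on which $\tau$ is this translation. Extend $\xi$ by zero and expand it in the characters of $D$,
\[\xi(x,d)=\sum_\chi\xi_\chi(x)\chi(d).\]
Only characters with $\chi(0,2)=-1$ occur, and these satisfy $\chi(d_e)^2=(-1)^{a(e)}$.

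The map $\zeta\mapsto\zeta^2/|\zeta|$ of $\mathbb C$, extended by $0\mapsto0$, preserves absolute values and is $2$-Lipschitz. Applying Eqn.~\ref{eqn: MSS} to $h=\xi_\chi^2/|\xi_\chi|$ gives
\[\sum_x|\xi_\chi(x)|^2\le4\sum_e|\chi(d_e)\xi_\chi(e^+)-\xi_\chi(e^-)|^2.\]
Now sum over $\chi$ and use Parseval's identity. For the last claim, a disconnected double cover would carry a non-zero, locally constant, odd function.
\end{proof}

\subsection*{The small cancellation group}
Let
\[H=\ip{S\mid\text{labels of closed paths in the graphs }B_n},\]
and let $\X$ be its Cayley graph. Suppose a reduced path of length at least $p_n$ in $B_n$ has the same label as a path in $B_m$. Then the two projections coincide, so $m=n$ and the paths differ by a deck transformation. Thus pieces in $B_n$ have length less than $p_n$, and $\bigsqcup B_n$ satisfies the graphical small cancellation condition $Gr'(1/100)$ of \cite{GS}.

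A \emph{block of level $n$} is the image $C$ of a label-preserving map $B_n\to\X$. For such a block we write $g(C)=g_n$ and $p(C)=p_n$. We need three standard facts.

\begin{enumerate}
\item[(S1)] Each map $B_n\to\X$ is an isometric embedding with convex image.
\item[(S2)] If $C\ne C'$ are blocks, then any two vertices of $C\cap C'$ are at distance less than $\min\{p(C),p(C')\}$.
\item[(S3)] Every non-trivial reduced closed path in $\X$ has a subpath which lies in some block $C$, has length at least $g(C)-3p(C)$, and has endpoints at distance at most $3p(C)$.
\end{enumerate}

Here (S1) is \cite[Lemma 2.15]{GS}. Fact (S2) follows from convexity and the remark on labels above, which also shows that a block determines its level and, up to deck transformations, its identification with $B_n$. Fact (S3) is Greendlinger's lemma. To obtain it, take a simple closed subpath and a disk diagram for it whose interior arcs are pieces \cite[Lemma 2.4]{GS}. By the curvature formula \cite[Lemma 2.14]{GS}, either the diagram is a single face, or it has at least two faces with one exterior arc and at most three interior arcs. In the second case, one of these exterior arcs does not have the base point in its interior.

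\section{A central extension of the small cancellation group}

We now replace the graphs $B_n$ by their double covers.

\begin{defin}\label{defin: group}
For $I\subset\mathbb N$, let $\Gamma_I$ be the group generated by $S$ and by central elements $z_n$, $n\in\mathbb N$, subject to the following relations:
\begin{enumerate}
\item $z_n^2=1$ for all $n$, and $z_n=1$ for $n\notin I$,
\item the label of each closed path $c$ in $B_n$ equals $z_n^{\sigma_n(c)}$.
\end{enumerate}
\end{defin}

\begin{remark}\label{remark: group}
Since $\sigma_n\ne0$, the finite set $S$ generates $\Gamma_I$. The quotient of $\Gamma_I$ by all the $z_n$ is $H$, and for $n\in I$ the quotient by the $z_m$ with $m\ne n$ is $\Gamma_{\{n\}}$. Reading labels from a base vertex gives a $1$-Lipschitz map $E_n\to\Gamma_I$ which takes $\tau$ to multiplication by $z_n$.
\end{remark}

The action in Theorem \ref{thm: main} is assembled from the following pieces.

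\begin{thm}\label{thm: one level}
Let $R\ge1$. For all large $n$, the group $\Gamma_{\{n\}}$ acts on an admissible Hilbert--Hadamard space $M$ so that
\[d(o,so)\le2/R\quad\text{for all }s\in S,\qquad d(o,z_no)\ge2,\]
for some point $o$ in a finite-dimensional convex piece of $M$.
\end{thm}

\subsection{Strategy}
Step 1 is to construct a proper action of $H$ on a Hilbert space using walls, together with cochains on $\X$ which represent $\sigma_n$ and agree on nearby edges of a wall. Step 2 is to turn these cochains into $1$-forms on the whole Hilbert space with small exterior derivative. Step 3 is to use the $1$-forms as a connection on a vector bundle, and to show that the total space has a metric of non-positive curvature. The generators will move the base point horizontally, while $z_n$ will act on the fibers by $-1$.

\subsection{Chains of blocks}
All of the small cancellation theory in Step 1 goes through one lemma. It says that a chain of blocks cannot be short-cut.

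\begin{lemma}\label{lemma: chain}
Let $C_1,\dots,C_k$ be blocks, with $k\ge2$ and $C_i\ne C_{i+1}$. Let $x_i\in C_i\cap C_{i+1}$ be vertices such that $d(x_{i-1},x_i)\ge3p(C_i)$ for $1<i<k$. If $\gamma$ is a geodesic from a vertex of $C_1$ to a vertex of $C_k$, and $x_0$ is its last vertex in $C_1$, then
\[d(x_0,x_1)<3p(C_1).\]
In particular, this inequality holds for every vertex $x_0\in C_1\cap C_k$.
\end{lemma}

\begin{proof}
Suppose $d(x_0,x_1)\ge3p(C_1)$. Start $\gamma$ at $x_0$ and stop it at its first vertex $y$ in $C_2\cup\dots\cup C_k$. Shorten the chain so that $k$ is the least index, at least $2$, with $y\in C_k$. Now $\gamma$ has no edge in any $C_i$. Also $y\notin C_{k-1}$. This is clear for $k>2$, and for $k=2$ the contrary would give $y=x_0\in C_1\cap C_2$, against (S2).

Join $x_0,x_1,\dots,x_{k-1},y$ by successive geodesics and remove the backtracking. By (S1) and (S2), the $i$-th geodesic lies in $C_i$ and loses less than $p(C_i)$ at each end. We obtain a reduced path $\beta=\beta_1\cdots\beta_k$, where $\beta_i\subset C_i$ is a geodesic of length greater than $p(C_i)$ for $i<k$. The last part $\beta_k$ is non-trivial since $y\notin C_{k-1}$. Hence $\beta\gamma^{-1}$ is a non-trivial reduced closed path. Let $q\subset C$ be the subpath given by (S3).

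By (S2), if $C_i\ne C$ then $q$ overlaps $\beta_i$ in length less than $p(C)$, and it cannot contain $\beta_i$ unless $i=k$. If $q$ contains an edge of some $\beta_i$ with $C_i=C$, it follows that $q$ consists of a part of $\beta_i$ and at most two such short overlaps, as $\gamma$ has no edge in $C$. Otherwise, $q$ consists of at most two short overlaps and a part of $\gamma^{-1}$. In both cases $q$ is a geodesic, extended by a total length less than $2p(C)$. Its endpoints are within $3p(C)$ of each other, so its length is at most $7p(C)$. This is less than $g(C)-3p(C)$, a contradiction.
\end{proof}

\section{Step 1: Walls and cochains}

Two edges of a block of level $n$ are \emph{parallel} in that block if they have the same image in $\Theta_n$. A \emph{wall} is a class of the equivalence relation on the edges of $\X$ generated by parallelism in all blocks. An \emph{$n$-wall} is a class of the finer relation generated by the blocks of level different from $n$. We denote the set of walls by $\W$.

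A closed path in a block crosses each wall an even number of times, and hence so does every closed path in $\X$. For $x\in H$, let $\phi(x)\in\ell^2(\W)$ be the indicator function of the set of walls crossed an odd number of times by a path from $1$ to $x$. The map $\phi$ is equivariant for the affine isometric action of $H$ on $\ell^2(\W)$ given by
\begin{equation}\label{eqn: action}
(hx)_{hw}=\begin{cases}x_w&\text{if }\phi(h)_{hw}=0,\\ 1-x_w&\text{if }\phi(h)_{hw}=1.\end{cases}
\end{equation}

\begin{lemma}\label{lemma: step 1}
With the notation above,
\begin{enumerate}
\item the action of $H$ on $\ell^2(\W)$ is proper, and
\item for each $n$ there is a function $\theta$ from the edges of $\X$ to $\F$ which is constant on $n$-walls and represents $\sigma_n$ on every block of level $n$.
\end{enumerate}
\end{lemma}

\begin{remark}
These walls are those of \cite{AO,Osa}, which build on \cite{Wise,AGS}, and (1) is a variant of the properness theorems proved there. We give a proof because we need it for the single covers $B_n$.
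\end{remark}

We begin with an observation used in both parts. If $e\ne e'$ are parallel in $C$, then a geodesic between their initial vertices projects to a non-trivial reduced closed path in $\Theta_n$, so it has length at least $g(C)$. Now suppose $e\ne e'$ lie in the same wall, or the same $n$-wall. Take a shortest sequence $e=e_0,\dots,e_k=e'$ witnessing this, with $e_{i-1}$ parallel to $e_i$ in a block $C_i$. Then
\begin{equation}\label{eqn: sequence}
C_i\ne C_{i+1}\qquad\text{and}\qquad d(e_{i-1}^-,e_i^-)\ge g(C_i).
\end{equation}
Thus, when $k\geq 2$, Lemma \ref{lemma: chain} applies to this chain in both directions, with $x_i=e_i^-$.

\subsection{Properness}
Let $\gamma$ be a geodesic from $1$ to $x$. It meets each block $C$ in a segment, possibly empty. Call $C$ \emph{long} if this segment has length at least $g(C)/2$. We claim the following.

\begin{quote}
$(*)$ If $e\ne e'$ are edges of $\gamma$ in the same wall, then $e$ lies in a long block $C$ in which it is parallel either to $e'$, or to an edge whose initial vertex is at distance less than $3p(C)$ from an endpoint of $\gamma\cap C$.
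\end{quote}

Take a sequence as in Eqn.~\ref{eqn: sequence} and let $C=C_1$. The claim is clear if $k=1$. If $k\ge2$, then Lemma \ref{lemma: chain} for the reversed chain shows that $e_k^-\notin C$. So, traveling along $\gamma$ from $e_0^-$ to $e_k^-$, the last vertex $u$ in $C$ is an endpoint of $\gamma\cap C$. The same lemma gives $d(u,e_1^-)<3p(C)$. Hence $d(u,e_0^-)>g(C)-3p(C)$ and $C$ is long. This proves $(*)$.

By $(*)$, an edge of $\gamma$ which lies in no long block is the only edge of $\gamma$ in its wall.

Next, let $C$ be a long block of level $n$, and let $u,u'$ be the endpoints of $\gamma\cap C$. Let $J$ be the set of edges of $\Theta_n$ which the projection of $\gamma\cap C$ traverses an odd number of times. If $J$ contains no cycle, then it is a simple path between the images of $u$ and $u'$. The lift of this path joins $u$ to $u'$, so it has length at least $g_n/2$. Thus, with or without a cycle, $J$ contains a reduced path of length $\lfloor g_n/2\rfloor$, which is a geodesic of $\Theta_n$. At least
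\[\lfloor g_n/2\rfloor-2(6p_n+2)\ge g_n/4\]
of its edges $f$ have initial vertex at distance at least $3p_n$ from the images of $u$ and $u'$.

Fix such an $f$, and let $e$ be a lift of $f$ in $\gamma\cap C$. Then $e$ lies in no other long block $C'$. Indeed, by (S2) the segment $\gamma\cap C'$ is not contained in $C$, so its overlap with $\gamma\cap C$ would contain $u$ or $u'$ and have length less than $p_n$. By $(*)$, the wall of $e$ therefore meets $\gamma$ exactly in the lifts of $f$ to $\gamma\cap C$, and these are odd in number.

The walls we have found are all distinct, and so
\[\|\phi(x)\|^2\ge\#\{\text{edges of $\gamma$ in no long block}\}+\sum_{C\text{ long}}g(C)/4.\]
A bound on $\|\phi(x)\|$ thus bounds the number of long blocks, their levels, and the number of remaining edges. As each $B_n$ is finite, it bounds the length of $\gamma$. This proves (1).

\subsection{The cochains}
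Consider the linear map
\[\bigoplus_{C\text{ of level }n}Z_1(C;\F)\longrightarrow\bigoplus_{n\text{-walls}}\F\]
which sends each edge to its $n$-wall. The classes $\sigma_n$ define a linear functional on the left, and $\theta$ is to be a functional on the right which induces it. So it suffices to show that this map is injective.

Suppose $(\zeta_C)$ is a non-zero element of the kernel. Consider the finite set of pairs $(C,e)$ with $e$ in the support of $\zeta_C$. Each $n$-wall accounts for an even number of pairs. Given a pair $(C,e)$, we may therefore choose a different pair $(C',e')$ with $e'$ in the $n$-wall of $e$. If $e=e'$, then $C\ne C'$. Otherwise, we join $e$ to $e'$ as in Eqn.~\ref{eqn: sequence} through blocks of level different from $n$. The support of $\zeta_{C'}$ contains a cycle, and hence a geodesic of length $\lfloor g_n/2\rfloor$. So it contains an edge $e''$ whose initial vertex is at distance at least $3p_n$ from that of $e'$. We repeat the process starting from $(C',e'')$.

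Eventually a starting pair $(C,e)$ recurs. Between its two occurrences we have a chain $C=C_1,\dots,C_k=C$ satisfying the hypotheses of Lemma \ref{lemma: chain}, with $d(x_{k-1},e^-)\ge3p_n$. As $e^-\in C_k\cap C_1$, this contradicts the lemma for the reversed chain. This completes the proof of Lemma \ref{lemma: step 1}.

\section{Step 2: Spreading out the twist}

Let $\Omega_n^0$ be the set of all $\theta$ as in Lemma \ref{lemma: step 1}(2). It is an $H$-invariant coset of a closed subgroup of the compact group $\F^{E(\X)}$. We also need to orient the walls, so we put
\[\Omega_n=\Omega_n^0\times\{\pm1\}^{\W},\]
where $H$ acts on the second factor by $(h\epsilon)_{hw}=(-1)^{\phi(h)_{hw}}\epsilon_w$. The action on $\Omega_n$ is by affine automorphisms, so it preserves the Haar probability measure.

Below, the norm of a tensor is its supremum over unit vectors. This is the norm for which our estimates are independent of the dimension.

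\begin{lemma}\label{lemma: step 2}
Let $0<\delta<1$. For all large $n$, there are smooth real $1$-forms $A^\omega$ on $\ell^2(\W)$, indexed by $\omega=(\theta,\epsilon)\in\Omega_n$, such that
\begin{enumerate}
\item $h^*A^{h\omega}=A^\omega$ for all $h\in H$,
\item for each edge $e$ of $\X$, the integral of $A^\omega$ over the segment $[\phi(e^-),\phi(e^+)]$ is $\pm\pi\theta(e)$, where $\theta(e)$ is viewed in $\{0,1\}$,
\item $A^\omega$ and $\nabla A^\omega$ are bounded uniformly in $\omega$, and $|dA^\omega|+|\nabla dA^\omega|\lesssim\delta$,
\item for each finite $\W'\subset\W$, the restriction of $A^\omega$ to $\R^{\W'}$ depends on only finitely many coordinates of $\omega$, and $A^\omega$ is the pullback of this restriction on the set where $|x_w|<1/4$ for all $w\notin\W'$.
\end{enumerate}
\end{lemma}

We now prove this lemma. Let $\rho$ be a large number, to be chosen in terms of $\delta$. Consider the pairs of edges which lie in the same wall and have endpoints $x,x'$, respectively, with $\|\phi(x)-\phi(x')\|^2<\rho$. By Lemma \ref{lemma: step 1}(1), there are finitely many such pairs up to the action of $H$, and each is joined by a sequence involving finitely many levels. So for all large $n$, every such pair lies in a single $n$-wall. Fix such an $n$.

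Let $Q\subset\ell^2(\W)$ be the set of vectors with entries in $\{0,1\}$, with the Hamming distance $d_Q(q,q')=\|q-q'\|^2$. Given $\omega=(\theta,\epsilon)$ and a wall $w$, let $Z_w\subset Q$ consist of the points $\phi(e^\pm)$ with $e\in w$ and $\theta(e)=1$. Define
\[c_w(q)=\max\{0,\,1-d_Q(q,Z_w)/\rho\},\]
with $c_w=0$ if $Z_w$ is empty. This function is $1/\rho$-Lipschitz on $Q$. By our choice of $n$,
\begin{equation}\label{eqn: values}
c_w(\phi(e^\pm))=\theta(e)\quad\text{for all }e\in w.
\end{equation}
By properness, each value $c_w(q)$ depends on only finitely many values of $\theta$.

Fix smooth functions $\eta,\kappa,b:\R\to[0,1]$ with the following properties.
\begin{itemize}
\item $\eta=0$ on $(-\infty,1/3]$, and $\eta(1-t)=1-\eta(t)$.
\item $\kappa=1$ on $[1/3,2/3]$, $\kappa=0$ outside $[1/4,3/4]$, and $\kappa(1-t)=\kappa(t)$.
\item $b=1$ on $(-\infty,1]$, and $b=0$ on $[2,\infty)$.
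\end{itemize}
Note that $(\kappa')^2\lesssim\kappa$, since $\kappa$ is non-negative with bounded second derivative.

We extend $c_w$ to $\ell^2(\W)$ by letting $c_w(x)$ be the expectation of $c_w(q)$, where the coordinates $q_{w'}$ are independent and equal to $1$ with probability $\eta(x_{w'})$. Finally, put
\[m(x)=\sum_w\kappa(x_w),\qquad\psi=b\big(\delta\log(1+m)\big),\qquad\alpha=\sum_w\epsilon_w\,c_w\,\eta'(x_w)\,dx_w,\]
and define
\[A^\omega=\pi\,\psi\,\alpha.\]

Near any point, these expressions involve only finitely many coordinates, so $A^\omega$ is smooth. Property (4) is immediate, and (1) follows from Eqn.~\ref{eqn: action} and the symmetries of $\eta$ and $\kappa$. Along the segment belonging to an edge $e\in w$, only the coordinate $x_w$ varies. There $m\le1$, so $\psi=1$, and $c_w=\theta(e)$ by Eqn.~\ref{eqn: values}. This gives (2).

It remains to prove (3). We have $|dm|\lesssim\sqrt m$ and $|\nabla^2m|\lesssim1$, and hence
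\begin{equation}\label{eqn: cutoff}
|d\psi|\lesssim\frac{\delta}{\sqrt{1+m}},\qquad|\nabla^2\psi|\lesssim\frac{\delta}{1+m}.
\end{equation}
Near a point $x$, the form $\alpha$ involves only the coordinates with $x_w\in[1/3,2/3]$. There are at most $m(x)$ of these, so $|\alpha|\lesssim\sqrt m$. On the support of $\psi$ there are at most $e^{2/\delta}$ of them. The first and second partial derivatives of $c_w$ are $\lesssim1/\rho$, being bounded multiples of averages of first and second differences of $c_w$ on $Q$. Now
\[d\alpha=\sum_w\epsilon_w\eta'(x_w)\,dc_w\wedge dx_w,\]
and the only term of $\nabla\alpha$ in which no $c_w$ is differentiated is the diagonal form $\sum_w\epsilon_wc_w\eta''(x_w)\,dx_w\otimes dx_w$, whose norm is $\lesssim1$. So we may choose $\rho$, depending only on $\delta$, such that
\[|d\alpha|+|\nabla d\alpha|\le\delta,\qquad|\nabla\alpha|\lesssim1\]
on the support of $\psi$. Combining these bounds with Eqn.~\ref{eqn: cutoff} and the formula $dA^\omega=\pi(d\psi\wedge\alpha+\psi\,d\alpha)$ gives (3). This proves Lemma \ref{lemma: step 2}.

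\section{Step 3: A metric of non-positive curvature}

In this section we prove Theorem \ref{thm: one level}. The metric combines a connection metric with a convex warping in the manner of Bishop and O'Neill \cite{BO}. Compare Anderson's metrics on vector bundles over negatively curved manifolds \cite{And}. Here the base is flat, and it is essential that the constant not depend on the dimensions.

\begin{lemma}\label{lemma: curvature}
There is an absolute constant $\delta_0>0$ with the following property. Let $\mathcal H$ and $\V$ be finite-dimensional Euclidean spaces, and let $\nabla=d+\mathcal A$ be an orthogonal connection on the bundle $\mathcal H\times\V\to\mathcal H$, with curvature $F$. Suppose that the operators $F(X,Y)$ and $(\nabla_ZF)(X,Y)$ have norm at most $\delta_0$ for all unit vectors $X,Y,Z\in\mathcal H$. Then
\begin{equation}\label{eqn: metric}
e^{|v|^2}|dx|^2+|dv+\mathcal Av|^2
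\end{equation}
is a complete metric of non-positive sectional curvature on $\mathcal H\times\V$.
\end{lemma}

\begin{proof}
The maps $x$ and $|v|$ are $1$-Lipschitz, so closed bounded sets are compact and the metric is complete.

From here on, inner products and norms refer to Eqn.~\ref{eqn: metric}, and $\delta_0\le1$. Let $X,Y,Z,Z'$ be horizontal lifts of constant vector fields, and let $U,V$ be vertical lifts of sections. Then $[X,Y]=-F(X,Y)v$ and $[X,U]=\nabla_XU$, and $|v|$ is constant in horizontal directions. Put
\[T(X,Y)=\ip{X,Y}v+\tfrac12F(X,Y)v,\]
and let $T_UX$ be the horizontal vector with $\ip{T_UX,Y}=\ip{T(X,Y),U}$. By the Koszul formula, the Levi-Civita connection is
\[D_XY=-T(X,Y),\quad D_UX=T_UX,\quad D_XU=\nabla_XU+T_UX,\quad D_UV=0.\]
Write $\mathcal R(P_1,P_2,P_3,P_4)=\ip{([D_{P_1},D_{P_2}]-D_{[P_1,P_2]})P_3,P_4}$. The fibers are flat and totally geodesic, so the components of $\mathcal R$ with three or four vertical entries vanish. Further,
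\begin{align*}
\mathcal R(X,Y,Z,Z')&=-\ip{T(Y,Z),T(X,Z')}+\ip{T(X,Z),T(Y,Z')}\\
&\qquad+\ip{T(Z,Z'),F(X,Y)v},\\
\mathcal R(X,Y,Z,U)&=\tfrac12\ip{(\nabla_YF)(X,Z)v-(\nabla_XF)(Y,Z)v,U},\\
\mathcal R(U,X,Y,V)&=-\ip{X,Y}\big(\ip{U,V}+2\ip{v,U}\ip{v,V}\big)\\
&\qquad-\tfrac12\ip{F(X,Y)U,V}+\ip{T_VX,T_UY}.
\end{align*}
All other components follow from these by the curvature symmetries and the first Bianchi identity.

Let $\mathcal R_0$ be the tensor obtained by setting $F$ and $\nabla F$ equal to zero. It is the curvature tensor of a warped product, and
\[\mathcal R_0(U,X,Y,V)=-\ip{X,Y}\big(\ip{U,V}+\ip{v,U}\ip{v,V}\big).\]
For unit horizontal vectors we have $\|F(X,Y)\|\le\delta_0e^{-|v|^2}$. Since $|v|^2e^{-|v|^2}\le1$, the formulas show that on unit vectors, each horizontal or vertical,
\begin{equation}\label{eqn: error}
|\mathcal R-\mathcal R_0|\lesssim
\begin{cases}
\delta_0|v|^2&\text{with no vertical entry},\\
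\delta_0|v|&\text{with one vertical entry},\\
\delta_0&\text{with two vertical entries}.
\end{cases}
\end{equation}

Every tangent plane has an orthonormal basis $P_1=X+U$, $P_2=Y+V$ with $\ip{X,Y}=0$, as one sees by diagonalizing the horizontal part of the metric on the plane. Put
\[t_1=|v||X||Y|,\qquad t_2=|X||V|,\qquad t_3=|Y||U|.\]
Then $\mathcal R_0(P_1,P_2,P_2,P_1)\le-(t_1^2+t_2^2+t_3^2)$. Expand $(\mathcal R-\mathcal R_0)(P_1,P_2,P_2,P_1)$ into its sixteen terms. By Eqn.~\ref{eqn: error} and the identity $|X||Y||U||V|=t_2t_3$, each non-zero term is $\lesssim\delta_0t_it_j$ in absolute value, for some $i,j$. So $\mathcal R(P_1,P_2,P_2,P_1)\le0$ once $\delta_0$ is small enough.
\end{proof}

\subsection*{Passing to infinite dimensions}
Fix $R\ge1$. Take $n$ large and the forms $A^\omega$ from Lemma \ref{lemma: step 2}, with $\delta$ a sufficiently small multiple of $\delta_0/R^3$. Let $\V=L^2(\Omega_n;\mathbb C)$, viewed as a real Hilbert space. Let $\mathcal A(X)$ be the operator of multiplication by the function $\omega\mapsto iA^\omega(X)$. On $\ell^2(\W)\times\V$ we consider the metric tensor
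\[G=R^{-2}e^{|v|^2}|dx|^2+|dv+\mathcal Av|^2.\]
The operators $\mathcal A(X)$ are skew-adjoint and commute with one another. So $F$ and $\nabla F$ are multiplication by $i\,dA^\omega$ and $i\,\nabla dA^\omega$. By the choice of $\delta$, they have norm at most $\delta_0$ relative to the base metric $R^{-2}|dx|^2$.

Exhaust $\W$ by an increasing sequence of finite sets $\W_j$. Exhaust the coordinates of $\Omega_n$ by an increasing sequence of finite sets $\Lambda_j$, chosen so that the restriction of $A^\omega$ to $\R^{\W_j}$ depends only on the coordinates in $\Lambda_j$. Let $\V_j\subset\V$ be the finite-dimensional space of functions of those coordinates. By Lemma \ref{lemma: curvature},
\[M_j=\R^{\W_j}\times\V_j\]
is a Hadamard manifold for the metric $G$.

Consider the linear reflection of $M_{j+1}$ in $M_j$. Multiplication by a function in $\V_j$ commutes with the orthogonal projection onto $\V_j$. Hence, by Lemma \ref{lemma: step 2}(4), this reflection preserves $G$ near $M_j$. So $M_j$ is totally geodesic in $M_{j+1}$. Being complete, it is convex and isometrically embedded. Thus $\bigcup M_j$ is a CAT(0) space. We let $M$ be its completion, which is again CAT(0).

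We check the tangent cones of $M$. Since $\mathcal A$ and its derivative are bounded, on each norm-bounded set the form $G$ is uniformly equivalent to the flat metric, and it is a Lipschitz function of the point. Since $|x|/R$ and $|v|$ are $1$-Lipschitz, sets which are bounded for the distance $d$ of $\bigcup M_j$ are bounded in norm. Comparing the lengths of straight segments and of geodesics, we see that $d$ and the norm have the same bounded sets and are bi-Lipschitz equivalent on them. So $M=\ell^2(\W)\times\V$ as a set. The same comparison shows that, for every $y_0\in M$,
\[\frac{d(y,y')}{|y-y'|_{G(y_0)}}\to1\quad\text{as }y,y'\to y_0,\ y\neq y'.\]
Distances in the tangent cone at $y_0$ are therefore pointwise limits of Hilbert distances. By Schoenberg's theorem, $M$ is a Hilbert--Hadamard space, and the $M_j$ show that it is admissible.

\subsection*{The action}
Given a word $r$ in $S^{\pm1}$, let $c_r$ be the path in $\X$ which starts at $1$ and reads $r$, and let $h\in H$ be its endpoint. Write $\theta(c_r)$ for the sum of $\theta$ along $c_r$. Define
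\[r\cdot(x,v)=(hx,v'),\qquad v'(\omega)=(-1)^{\theta(c_r)}\,v(h^{-1}\omega)\quad\text{for }\omega=(\theta,\epsilon).\]
Since $\theta(c_{rr'})=\theta(c_r)+(h^{-1}\theta)(c_{r'})$, this is an action of the free group on $S$. It preserves $G$, by Lemma \ref{lemma: step 2}(1), the invariance of the measure, and the fact that the sign does not depend on $x$. Each $r$ maps each $M_j$ into some $M_{j'}$. So $r$ and its inverse are $1$-Lipschitz, and the action on $M$ is isometric.

Suppose $r$ is the label of a closed path $c$ in $B_m$, so that $h=1$. If $m=n$, then $\theta(c_r)=\sigma_n(c)$ for every $\theta\in\Omega_n^0$. If $m\ne n$, then $\theta(c_r)=0$, because $\theta$ agrees on edges which are parallel in a block of level $m$. The relations of Definition \ref{defin: group} thus hold, and we have an action of $\Gamma_{\{n\}}$ with
\[z_n(x,v)=(x,-v).\]

Let $o=(0,\mathbf 1)$, where $\mathbf 1$ is the constant function. Take $s\in S$. By Lemma \ref{lemma: step 2}(2), parallel transport along the unit segment $[0,\phi(s)]$ is multiplication by $(-1)^{\theta(c_s)}$. So the horizontal lift of this segment joins $o$ to $so$, and it has length $\sqrt e/R<2/R$. On the other hand, the midpoint of $[o,z_no]$ is fixed by the involution $z_n$, so it lies in the set $v=0$. As $|v|$ is $1$-Lipschitz, $d(o,z_no)\ge2$. This proves Theorem \ref{thm: one level}.

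\section{Proofs of the main results}

Choose $n_1<n_2<\cdots$ so that Theorem \ref{thm: one level} holds for $n_k$ with $R=k^2$. Let $N_k$ be the resulting pointed space, with its distances multiplied by $k$. Put
\[\Gamma=\Gamma_I,\qquad I=\{n_1,n_2,\dots\}.\]
By Remark \ref{remark: group}, $\Gamma$ acts on $\ell^2(\W)$ and on each $N_k$. A generator moves the base point of $N_k$ by at most $2/k$, and these numbers are square summable. So $\Gamma$ acts on the $\ell^2$-product of $\ell^2(\W)$ and the $N_k$. By Lemma \ref{lemma: product}, this product is an admissible Hilbert--Hadamard space.

To see that the action is proper, consider the elements which move the base point by at most $L$. By Lemma \ref{lemma: step 1}(1), they have finitely many images in $H$. Two of them with the same image differ by a product of distinct $z_{n_k}$ which moves the base point by at most $2L$. If $z_{n_k}$ occurs in this product, then the displacement in $N_k$ is at least $2k$, so $k\le L$. Hence there are only finitely many such elements.

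This also shows that the $z_{n_k}$ are distinct, so their word lengths $|z_{n_k}|$ tend to infinity.

We turn to the failure of coarse embeddability. Recall that a uniform embedding is an injective map which is uniformly continuous, with uniformly continuous inverse on its image. The passage from Hilbert space to the spaces below follows Ozawa's argument for expanders \cite{Oza}.

\begin{lemma}\label{lemma: banach}
Let $Y$ be a Banach space whose unit sphere uniformly embeds into Hilbert space. There is a constant $K$ such that, for every $n$ and every $1$-Lipschitz map $f:E_n\to Y$, some vertex $x$ satisfies $\|f(x)-f(\tau x)\|\le K$.
\end{lemma}

\begin{proof}
Let $J$ be a uniform embedding of the sphere. There is $c>0$ with $\|J(y)-J(-y)\|\ge c$ for all unit vectors $y$. Suppose $\|f(x)-f(\tau x)\|>K$ for every $x$, and put
\[u(x)=\frac{f(x)-f(\tau x)}{\|f(x)-f(\tau x)\|},\qquad\xi(x)=J(u(x))-J(-u(x)).\]
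Then $\xi\circ\tau=-\xi$ and $\|\xi\|\ge c$. The map $u$ changes by at most $4/K$ along each edge. So for $K$ large, depending only on $J$, the map $\xi$ changes by at most $c/4$ along each edge. Since $E_n$ has three times as many edges as vertices, Lemma \ref{lemma: gap} gives $c^2\le12(c/4)^2$, which is absurd.
\end{proof}

Suppose $\Gamma$ had a coarse embedding into such a space $Y$. After scaling, we may take it to be $1$-Lipschitz. Compose it with the maps $E_n\to\Gamma$ of Remark \ref{remark: group}, for $n\in I$. As $z_n$ is central, the images of $x$ and $\tau x$ in $\Gamma$ are at distance $|z_n|$ for every $x$. Their images in $Y$ are then at distance at least $\rho_-(|z_n|)$, which tends to infinity. This contradicts Lemma \ref{lemma: banach} and proves Theorem \ref{thm: main}.

For Corollary \ref{cor: graphs}, we take the graphs $E_n$ with $n\in I$. Since $d(x,\tau x)\ge g_n$, Lemma \ref{lemma: banach} rules out coarse embeddings into Hilbert space with common control functions.

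On the other hand, suppose $x,y\in E_n$ have images at distance at most $L$ in $\Gamma$. By (S1), their projections to $B_n$ are within $L$, so $y$ is within $L$ of $x$ or of $\tau x$. The second case forces $|z_n|\le2L$, which happens for only finitely many $n$. Thus the maps $E_n\to\Gamma$ are coarse embeddings with common control functions. Compose them with the orbit map. By admissibility, each of the finite images can be moved, by a distance at most $1$, into a closed convex subset which is a finite-dimensional Riemannian manifold. Such a subset is complete and CAT(0), and hence is a Hadamard manifold. This proves the corollary.

\section{Final thoughts}

The warping in Eqn.~\ref{eqn: metric} makes the curvature unbounded below, and our space contains an infinite-dimensional flat. We do not know whether these features are needed.

\begin{question}
Does a finitely generated group which acts properly on a complete, simply-connected Hilbert manifold of pinched negative curvature coarsely embed into Hilbert space?
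\end{question}

Our construction also uses infinitely many levels, each contributing new relations and a central involution.

\begin{question}
Can the group in Theorem \ref{thm: main} be taken to be torsion-free, or finitely presented?
\end{question}

\end{document}
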